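\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kreis}{\mathbb{T}^1}
\newcommand{\proj}{\mathbb{P}^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sch}{\operatorname{Sch}}
\newcommand{\arsinh}{\operatorname{arsinh}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{bem}[thm]{Remark}
\numberwithin{equation}{section}

\title{\Large\textsc{Strangely Dispersed Minimal Sets in Real-Analytic Quasiperiodically Forced Circle Diffeomorphisms}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct real-analytic quasiperiodically forced circle diffeomorphisms, homotopic to the identity, which have rationally independent rotation numbers and are topologically transitive but not minimal. Their unique minimal set is strangely dispersed and misses a horizontal annulus. Thus the minimality statement of Denjoy's theorem fails under quasiperiodic forcing even in the analytic category. This answers questions of J\"ager and Keller and of Glendinning, J\"ager and Stark. The examples are arbitrarily small nonlinear perturbations of the Harper map.
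\end{abstract}

\section{Introduction}

The Harper map
\begin{equation}\label{e.harper}
(\theta,x)\ \mapsto\ \Big(\theta+\omega,\ E-b\cos(2\pi\theta)-\frac1x\Big)
\end{equation}
on $\kreis\times\proj$, where $\kreis=\R/\Z$ and $\proj=\R\cup\{\infty\}$, is a standard example of a quasiperiodically forced (QPF) circle diffeomorphism. A basic question about this class of maps is how much of Denjoy's theorem survives the forcing. An unforced $C^2$ circle diffeomorphism with irrational rotation number is minimal. In the forced case Herman \cite{H} showed that there is still a well-defined rotation number $\rho$, and the natural substitute for irrationality is the rational independence of $1,\omega,\rho$.

Under this assumption J\"ager and Keller \cite{JK} proved that a sufficiently smooth map is topologically transitive. They left open whether it has to be minimal, but showed that a proper minimal set would have a very peculiar structure. The same question remains in the Poincar\'e-type classification of J\"ager and Stark \cite{JS}. Minimality has been proved for certain families with strange non-chaotic attractors by Bjerkl\"ov \cite{B} and J\"ager \cite{J}. In the opposite direction, B\'eguin, Crovisier, J\"ager and Le Roux \cite{BCJL} constructed transitive non-minimal QPF circle \emph{homeomorphisms}. Glendinning, J\"ager and Stark \cite{GJS} named the minimal sets in question `strangely dispersed' and found them in the forced Arnold map, at parameters where it is \emph{not invertible}. They asked whether the phenomenon can occur in smooth, and in particular in analytic, QPF circle diffeomorphisms.

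We show that it can. The examples are limits of maps with rational frequencies, and each step of the construction is a slow-fast problem. Several ideas have earlier sources. Orbits which pass from an attracting to a repelling branch of fixed points are known as canards; see \cite{F} for maps and \cite{GI} for flows on the torus. The renormalisation of the linear Harper equation near a rational frequency goes back to the work of Wilkinson and of Helffer and Sj\"ostrand \cite{HS}; see also \cite{BF}. The summation formula in Section~\ref{Canards} is classical, and was used for equations with small step size by Fruchard and Sch\"afke \cite{FS}. There are two new ingredients. The first is a way to prescribe the exponentially small splitting of a canard, by means of perturbations which have poles in the \emph{fibre} variable at a fixed distance from the real line. The second is a class of maps which reproduces itself under the resulting renormalisation.

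\section{Main Results}

We identify $\proj$ with a circle. A QPF circle diffeomorphism is a map $f(\theta,x)=(\theta+\omega,f_\theta(x))$ of the torus with $\omega$ irrational, whose fibre maps $f_\theta$ are orientation-preserving diffeomorphisms. We always assume that $f$ is homotopic to the identity, and write $f^n_\theta$ for the fibre maps of $f^n$. For a lift $\tilde f$ the limit $\rho=\lim_{n\to\infty}\frac1n(\tilde f^n_\theta(x)-x)$ exists and does not depend on $(\theta,x)$ \cite{H}.

\begin{definition}[\cite{GJS}]\label{d.sd}
A minimal set $M$ of $f$ is \emph{strangely dispersed} if each of its connected components lies in one fibre, while the projection to $\kreis$ of each non-empty relatively open subset of $M$ has non-empty interior.
\end{definition}

We need the following known facts.

\begin{thm}[\cite{JK}; \cite{BCJL,HY}]\label{t.known}
Let $f$ be a $C^2$ QPF circle diffeomorphism such that $1,\omega,\rho$ are rationally independent. Then $f$ is topologically transitive and has exactly one minimal set.
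\end{thm}

A holomorphic function is called \emph{real} if it commutes with complex conjugation. We consider the perturbations
\begin{equation}\label{e.f}
f(\theta,x)\ =\ \Big(\theta+\omega,\ 2+b-b\cos(2\pi\theta)-\frac1x+\xi(x)\Big)
\end{equation}
of (\ref{e.harper}), where $\xi$ is real and holomorphic near $\proj$ in the Riemann sphere $\hat\C$. If $\xi$ is small on a given neighbourhood of $\proj$, then $f$ is a real-analytic diffeomorphism of the torus, homotopic to the identity.

\begin{thm}\label{t.main}
For every sufficiently large $b$ there are $R>0$ and a neighbourhood $\mathcal N$ of $\proj$ in $\hat\C$ with the following property. There exist real holomorphic functions $\xi$ on $\mathcal N$, with $\sup_{\mathcal N}|\xi|$ arbitrarily small, and frequencies $\omega$ such that the map (\ref{e.f}) satisfies:
\begin{itemize}
\item[(i)] $1,\omega,\rho$ are rationally independent, and $f$ is topologically transitive.
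\item[(ii)] $f$ is not minimal. Its unique minimal set $M$ is contained in $\kreis\times[-R,R]$.
\item[(iii)] $M$ is strangely dispersed.
\end{itemize}
\end{thm}

\begin{bem}
(a) Every orbit closure contains $M$. Hence a residual set of orbits is dense in the torus, while every fibre contains a point whose orbit never enters the annulus $\{|x|>R\}$.

(b) The frequency is produced by the construction and can be taken Liouville. The proof does not give Diophantine examples. It also uses the nonlinearity $\xi$ in an essential way, and says nothing about the Harper map itself.
\end{bem}

The plan is as follows. For $\omega=p/q$ we have an arc of periodic points which is attracting at its left end and repelling at its right end. Heteroclinic orbits lead from the right end back to the orbit of the left end, in either direction around the circle, and they jump over $\{|x|>R\}$. When $\omega$ is increased slightly, orbits drift along the arc and return by one of these two routes. In Section~\ref{Canards} we compute the return map and show that it contains a free trigonometric polynomial. In Section~\ref{Good} we choose this polynomial so that the same picture reappears at the new frequency. In Section~\ref{Limit} we pass to the limit, using the choice between the two routes to destroy all rational relations.

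\section{Canards and Renormalisation}\label{Canards}

In this section $f$ has the form (\ref{e.f}), with $\omega=p/q$ in lowest terms. The function $\xi$ is real and holomorphic on $\hat\C\setminus P$, where $P\subset\C\setminus\R$ is compact, and the fibre maps are orientation-preserving diffeomorphisms of $\proj$.

\begin{definition}\label{d.arc}
Let $\mathcal R=I+i[-h,h]$, with $I$ a compact interval, and let $\Gamma$ be real and holomorphic near $\mathcal R$. Suppose that $\Gamma_k(\theta):=f^k_\theta(\Gamma(\theta))$ lies in $\C\setminus P$ for $0\le k\le q$, that $\Gamma_q=\Gamma$, and that $(f^q_\theta)'(\Gamma(\theta))=e^{\varphi(\theta)}$ with $\varphi$ real and holomorphic. We call $\Gamma$ a \emph{canard arc} if the following hold on $\mathcal R$.
\begin{itemize}
\item[(A1)] $|\im\varphi|\le1$, and $\varphi$ has a single zero $\theta_0$, which is simple. On each horizontal line $\re\varphi$ vanishes exactly once, and is negative to the left and positive to the right of this point.
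\item[(A2)] Let $\Phi(\theta)=\int_{\theta_0}^\theta\varphi$. There are points $\theta_a<\theta_0<\theta_r=\theta_a+1/q$ in $I$ with $\Phi(\theta_a)=\Phi(\theta_r)=:c>2h$, and $\Phi>c+2h$ at the endpoints of $I$.
\item[(A3)] There are $0\le k_*<q$ and an interior point $\theta_*$, with $\im\theta_*>0$ and $\re\varphi(\theta_*)=0$, such that $x_*:=\Gamma_{k_*}(\theta_*)\notin\R$ and $\Gamma'_{k_*}(\theta_*)\ne0$. The pair $(k_*,\theta_*)$ is the only solution of $\Gamma_k(\theta)=x_*$ with $0\le k<q$.
\end{itemize}
We put $\mathcal C=\bigcup_k\Gamma_k([\theta_a,\theta_r])\subset\R$.
\end{definition}

The map $f^q_{\theta_r}$ has the repelling fixed point $x_r=\Gamma(\theta_r)$, with multiplier $\lambda=e^{\varphi(\theta_r)}$. The orbit of $(\theta_a,\Gamma(\theta_a))$ meets the same fibre in an attracting fixed point $x_a$, with multiplier $1/\mu=e^{\varphi(\theta_a)}$. Let $\Psi$ be the local linearising map with $\Psi(0)=x_r$, $\Psi'(0)=1$ and $f^q_{\theta_r}(\Psi(X))=\Psi(\lambda X)$. The \emph{orbit of} $X\in\C$ is the sequence
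\[
z_k(X)\ =\ f^{k+Lq}_{\theta_r}\big(\Psi(\lambda^{-L}X)\big),\qquad k\in\Z,\quad L\text{ large}.
\]
Let $\mathcal A$ be the set of $X$ whose orbit is defined, stays in $\C\setminus(P\cup\{x_*,\bar x_*\})$, and satisfies $z_{nq}(X)\to x_a$ as $n\to\infty$. This set is open and invariant under multiplication by $\lambda^{\pm1}$. The \emph{transition map}
\[
H(X)\ =\ \lim_{n\to\infty}\mu^n\big(z_{nq}(X)-x_a\big)
\]
is holomorphic on $\mathcal A$, and $H(\lambda X)=H(X)/\mu$.

Choose $0\le q_0<q$ with $q_0p\equiv-1\bmod q$, and put
\begin{equation}\label{e.freq}
q_N=Nq+q_0,\qquad p_N=\frac{pq_N+1}{q},\qquad \delta=\frac1{q_N}.
\end{equation}
For the frequency $p_N/q_N$, the $q$-th iterate moves $\theta$ by $\delta$.

\begin{prop}\label{p.renorm}
Suppose $f$ has a canard arc. Let $c_0>0$, and let $K\ge1$ satisfy $30Kh\le c$. There are $\tau_1\in\R$, an infinite set of integers $N$ and, for every real trigonometric polynomial $V$ of period $1$ and degree at most $K$, real functions $\xi_{N,V}$ depending affinely on $V$, with the following properties as $N\to\infty$. Here $f_{N,V}$ is the map (\ref{e.f}) given by $p_N/q_N$ and $\xi_{N,V}$, and all statements are uniform for bounded $V$.
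\begin{itemize}
\item[(a)] $\xi_{N,V}-\xi$ is holomorphic outside a compact set which shrinks to $\{x_*,\bar x_*\}$, and tends to $0$ locally uniformly on $\hat\C\setminus\{x_*,\bar x_*\}$.
\item[(b)] Let $\mathcal K\subset\C\times\mathcal A$ be compact and let $L$ be a large fixed integer. In the chart
\[
\Pi(\tau,X)=\big(\theta_r+\delta(\tau+\tau_1-L),\ \Psi(\lambda^{-L}X)\big)
\]
the maps $f_{N,V}^q$ and $f_{N,V}^{q_N}$ converge uniformly on $\mathcal K$ to $(\tau+1,\lambda X)$ and $(\tau,G_\tau(X))$ respectively, where
\begin{equation}\label{e.limit}
G_\tau(X)\ =\ \lambda^\tau V(\tau)+c_0(\lambda\mu)^\tau H(X).
\end{equation}
\item[(c)] Consider the fibre coordinates of the first $q_N$ points of the orbit of $\Pi(\tau,X)$, for $(\tau,X)\in\mathcal K$. The first $2Lq$ of them converge to $z_k(X)$, $-Lq\le k<Lq$. The others lie in any prescribed neighbourhood of $\mathcal C$, provided $L$ and then $N$ are large.
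\end{itemize}
\end{prop}

The proof occupies the rest of this section. Constants $C$ may depend on $f$ and $\Gamma$, but not on $N$. Put $\kappa=\sqrt\delta$. For $y=\im\theta_*+o(1)$ and $E\in[c+h/2,c+3h/4]$ let
\[
\Omega_j=\{\theta\in\mathcal R:\ |\im\theta|\le y+j\kappa,\ \re\Phi(\theta)\le E+j\kappa\},\qquad 0\le j\le5 .
\]
By (A1) and (A2), each horizontal slice of $\Omega_j$ is a segment on which $\re\Phi$ first decreases and then increases. Let $\Phi_*(t)$ be the minimum of $\re\Phi$ at height $t$. This function is even and $1$-Lipschitz, and $\Phi_*(0)=0$.

We first solve $S(\theta+\delta)-S(\theta)=s(\theta)$ on $\Omega_j$, for $s$ holomorphic on $\Omega_{j+1}$. Let $\ell^-$ and $\ell^+$ be the left and right components of the level set $\re\Phi=E+(j+\frac12)\kappa$ in $\Omega_{j+1}$, oriented upwards. They are transverse to the horizontal direction. Define
\begin{align*}
C^\pm(\theta)&=\frac1{2i\delta}\int_{\ell^\pm}s(\zeta)\cot\frac{\pi(\zeta-\theta)}\delta\,d\zeta,\\
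S^-s(\theta)&=C^-(\theta)+\sum_{n<0}s(\theta+n\delta),\qquad
S^+s(\theta)=C^+(\theta)-\sum_{n\ge0}s(\theta+n\delta),
\end{align*}
where the sums contain only points between $\ell^-$ and $\ell^+$. We put
\begin{equation}\label{e.delta}
\Delta s\ =\ S^-s-S^+s\ =\ C^--C^++\sum_n s(\,\cdot+n\delta).
\end{equation}

\begin{lem}\label{l.sum}
Both $S^\pm s$ are holomorphic solutions on $\Omega_j$, bounded by $C\delta^{-1}\sup|s|$, and $\Delta s$ is $\delta$-periodic. They are real if $s$ is. Suppose $|s|\le e^{-\re\Phi/\delta}$ at height $t$ and within distance $\delta$ of $\ell^\pm$. Then at height $t$
\[
|\Delta s|\le C\delta^{-1}e^{-\Phi_*(t)/\delta},\qquad
|S^\pm s|\le C\delta^{-1}e^{-\re\Phi/\delta}\quad\text{where }\pm\re\varphi\ge0 .
\]
\end{lem}

\begin{proof}
The functions $C^\pm$ are $\delta$-periodic. When a point $\theta+n\delta$ crosses $\ell^\pm$ from left to right, $C^\pm$ jumps by $-s(\theta+n\delta)$, and this cancels the jump of the sum. The difference equation and the symmetry are immediate. Moving the path by at most $\delta$, we can keep it at distance $\delta/C$ from $\theta+\delta\Z$, so that the cotangent is bounded. The sums have $O(1/\delta)$ terms, and the estimates follow from the shape of $\re\Phi$ on horizontal slices.
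\end{proof}

The same formulas and estimates apply if $s$ has singularities away from $\ell^\pm$, on all lines which miss them. By (\ref{e.delta}), a single simple pole of $s$ gives a periodic row of poles of $\Delta s$ with the same residue.

Now let $g$ be a map of the form (\ref{e.f}) with frequency $p_N/q_N$, and let $\chi$ be a real holomorphic function. We write $\chi_k(\theta)=g^k_\theta(\chi(\theta))$ and $a(\theta)=(g^q_\theta)'(\chi(\theta))$. Adding a function $u(x)$ to the fibre maps of $g$ changes $\chi_q$, to first order, by
\[
\mathcal Lu=\sum_{k=0}^{q-1}\beta_k\cdot u\circ\chi_k ,
\]
where $\beta_k$ is the product of the fibre derivatives at $\chi_{k+1},\dots,\chi_{q-1}$. We assume that
\begin{equation}\label{e.close}
\begin{gathered}
\chi_k,\ a,\ \beta_k\text{ are holomorphic on }\Omega_5\text{ and differ by }O(\delta)\\
\text{from the corresponding functions for }f\text{ and }\Gamma.
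\end{gathered}
\end{equation}
In particular the $\beta_k$ are bounded away from $0$, and positive on the real axis. The function $s_0=\log a-(\Phi(\cdot+\delta)-\Phi)/\delta$ is $O(\delta)$. Therefore
\begin{equation}\label{e.W}
W:=\exp(\Phi/\delta+S^-s_0)=\exp(\Phi/\delta+O(1))
\end{equation}
solves $W(\theta+\delta)=a(\theta)W(\theta)$ on $\Omega_4$. On $\Omega_3$ we define
\[
\mathcal Tu=\Delta\big(\mathcal Lu/(aW)\big).
\]

Put $y_1=y+2\kappa$, and let $I_*$ be the horizontal segment of length $\delta$ at height $y_1$ whose midpoint satisfies $\re\varphi=0$. A \emph{control} is a real function
\[
u(x)=u_0+\int\frac{d\nu(z)}{x-z},\qquad \|u\|:=|u_0|+\|\nu\|,
\]
where $\nu$ is a complex measure on the union of $\chi_{k_*}(I_*)$ and its conjugate. The next lemma is the key point of this section: controls produce any periodic function, at no exponential cost.

\begin{lem}\label{l.control}
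Let $U$ be real, $\delta$-periodic and holomorphic near $\{|\im\theta|\le y_1\}$. There is a control $u$, depending linearly on $U$, such that $\mathcal Tu=U$ for $|\im\theta|<y_1$ and
\[
\|u\|\ \le\ \delta^{-C}\sup_{|\im\theta|\le y_1}e^{\Phi_*(\im\theta)/\delta}|U(\theta)| .
\]
\end{lem}

\begin{proof}
Means are taken over a period on the real axis. For the constant control $1$, the terms of the sum in (\ref{e.delta}) are positive there, the term closest to $\theta_0$ is at least $1/C$, and $C^\pm$ are exponentially small. So $\mathcal T1$ has mean at least $1/C$. By Lemma~\ref{l.sum}, $|\mathcal T1|\le C\delta^{-1}e^{-\Phi_*(\im\theta)/\delta}$. Subtracting a multiple of $\mathcal T1$, we may assume that $U$ has mean zero.

Let $\zeta\in I_*$ and $v_\zeta(x)=1/(x-\chi_{k_*}(\zeta))$. By (A3), (\ref{e.close}) and Cauchy's estimate, $\mathcal Lv_\zeta$ has exactly one pole in $\Omega_4$, at $\zeta$, and $|\mathcal Lv_\zeta(\theta)|\le C/|\theta-\zeta|$. The residue of $\mathcal Tv_\zeta$ at $\zeta$ is $\beta_{k_*}/(\chi_{k_*}'aW)$, and its modulus is comparable to $e^{-\Phi_*(y_1)/\delta}$. Hence there is a linear combination $u_\zeta$ of $v_\zeta$ and $1$, with coefficients at most $\delta^{-C}e^{\Phi_*(y_1)/\delta}$, such that
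\[
\mathcal Tu_\zeta(\theta)=\frac1{e^{2\pi i(\theta-\zeta)/\delta}-1}+h_\zeta(\theta),
\]
where $h_\zeta$ is periodic, holomorphic for $|\im\theta|\le y_1+\kappa$, and has mean zero. On the boundary of this strip Lemma~\ref{l.sum} gives $|h_\zeta|\le\delta^{-C}e^{\kappa/\delta}$, because $\Phi_*$ is $1$-Lipschitz. Expanding in a Fourier series, we get
\[
|h_\zeta|\le\delta^{-C}e^{(1-2\pi)\kappa/\delta}=o(1)\qquad\text{for }|\im\theta|\le y_1 .
\]

Let $u_U$ be the sum of $u^0=\delta^{-1}\int_{I_*}U(\zeta)u_\zeta\,d\zeta$ and its reflection $\overline{u^0(\bar x)}$. Below $I_*$ the kernel above equals $\sum_{n\ge1}e^{2\pi in(\zeta-\theta)/\delta}$. So it reproduces the negative Fourier modes of $U$, and its reflection reproduces the positive ones. Thus $\mathcal Tu_U=U+\mathcal EU$, where $\mathcal E$ is an operator of norm $o(1)$ on the real periodic functions of mean zero which are holomorphic in the strip $|\im\theta|<y_1$ and continuous on its closure. Replace $U$ by $(1+\mathcal E)^{-1}U$. The bound follows since the supremum of $|U|$ is attained at height $\pm y_1$.
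\end{proof}

\begin{lem}\label{l.newton}
For large $N$ there are $g$ and $\chi$ which satisfy (\ref{e.close}) for some choice of $y$ and $E$, such that the defect $D(\theta)=g^q_\theta(\chi(\theta))-\chi(\theta+\delta)$ is bounded by $e^{-3c/\delta}$ on $\Omega_5$. The function which has been added to $\xi$ has the properties in Proposition~\ref{p.renorm}(a).
\end{lem}

\begin{proof}
We start with formal series $\chi=\Gamma+\sum_{n\ge1}\delta^n\chi^{(n)}$ and $\xi+\sum_{n\ge1}\delta^nu_n$, where the $u_n$ are real constants. At order $n$ the equation $D=0$ prescribes $(e^\varphi-1)\chi^{(n)}+u_n\mathcal L1$ in terms of earlier coefficients, with $\mathcal L$ taken at $\delta=0$. By (A1) the only zero of $e^\varphi-1$ is the simple zero $\theta_0$, and $\mathcal L1(\theta_0)>0$. So the equation can be solved on $\mathcal R$. Truncation gives (\ref{e.close}) and $|D|\le\delta^{n_0}$, for any fixed $n_0$.

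Next we apply Newton's method, starting from $y=\im\theta_*$ and $E=c+3h/4$. Suppose $|D|\le\epsilon$ on $\Omega_5$. By Lemmas~\ref{l.sum} and~\ref{l.control} there is a control $u$ with $\|u\|\le\delta^{-C}\epsilon$ such that $s=(D+\mathcal Lu)/(aW)$ satisfies $\Delta s=0$ for $|\im\theta|<y_1$. On $\Omega_1$ put $\dot\chi=WS^-s=WS^+s$. Using the first expression where $\re\varphi\le0$ and the second elsewhere, we get $|\dot\chi|\le\delta^{-C}\epsilon$. Moreover
\[
\dot\chi(\theta+\delta)=a\dot\chi+D+\mathcal Lu .
\]
Add $u$ to the fibre maps and $\dot\chi$ to $\chi$. By (A3), the singularities of this and all earlier controls have distance at least $\kappa/C$ from the sets $\Gamma_k(\Omega_1)$. Taylor's formula therefore bounds the new defect on $\Omega_0$ by $\delta^{-C}\epsilon^2$. We continue with $\Omega_0$ in the role of $\Omega_5$.

The exponents $C$ do not depend on $n_0$ or on the step. If $n_0$ is large, each step replaces $\epsilon$ by at most $\epsilon^{3/2}$, and the sum of all corrections is $O(\delta^{10})$. So (\ref{e.close}) persists. After $O(\log(1/\delta))$ steps the defect is below $e^{-3c/\delta}$, and $y$ and $E$ have decreased by $O(\kappa\log(1/\delta))=o(1)$.
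\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{p.renorm}]
Take $g$ and $\chi$ from Lemma~\ref{l.newton}. Let $u$ be the control with
\[
\mathcal Tu(\theta)=V\big((\theta-\theta_r)/\delta\big)/W(\theta_r),
\]
and obtain $f_{N,V}$ by adding $u$ to the fibre maps of $g$. As $(1+2\pi K)h\le c/4$, we have
\[
\|u\|\le\delta^{-C}e^{(-c+h+2\pi Kh)/\delta}\le\epsilon:=e^{-2c/(3\delta)} .
\]
This proves (a). We first prove the rest with $\tau_1=0$ and some constant in place of $c_0$.

Put $\vartheta_j=\theta_r+\delta(\tau+j-N)$, so that $\vartheta_0=\theta_a+O(\delta)$. After $Lq+q_0+jq$ iterates, the orbit of $\Pi(\tau,X)$ is in the fibre over $\vartheta_j$. Write its position as $\chi(\vartheta_j)+e_j$, and put $w_j=W(\vartheta_j)/W(\theta_r)$. The $O(1)$ term in (\ref{e.W}) is holomorphic, and so has bounded derivative near $[\theta_a,\theta_r]$. Hence, along a subsequence of $N$ which does not depend on $V$, we have for fixed $j$
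\[
w_j\to c_1\mu^{-\tau-j},\qquad w_{N-j}\to\lambda^{\tau-j},
\]
with $c_1>0$. By (A1) and (A2), also $e^{-c/\delta}/C\le|w_j|\le Ce^{-\min(j,N-j)/C}$.

Fix $n\ge L$. Since $f^{q_0}_{\theta_r}$ maps $x_a$ to $\Gamma(\theta_a)$ with positive derivative, the definition of $H$ gives
\begin{equation}\label{e.entry}
\lim_{n\to\infty}\lim_{N\to\infty}e_n/w_n=c_2\mu^\tau H(X),\qquad c_2>0 .
\end{equation}
As long as $e_j$ is small,
\[
e_{j+1}=a(\vartheta_j)e_j+\mathcal Lu(\vartheta_j)+O(|e_j|^2+\epsilon^2).
\]
Let $\sigma_j=\sum_{i=n}^{j-1}\mathcal Lu(\vartheta_i)/w_{i+1}$. By (\ref{e.delta}) we have $\sigma_{N-n}=V(\tau)+o(1)$, because the omitted terms contribute $O(\epsilon/\delta)$ for fixed $n$. Summing from the left if $\re\vartheta_j\le\theta_0$ and from the right otherwise, we find $|w_j\sigma_j|\le C(|w_j|+\epsilon/\delta)$.

So, as long as $e_j/w_j-\sigma_j$ stays within distance $1$ of $e_n/w_n$, we have $|e_j|\le C(|w_j|+\epsilon/\delta)$, and the increments of $e_j/w_j-\sigma_j$ are $O(|w_j|+\epsilon^2\delta^{-2}/|w_j|)$. Their sum over $n\le j<N-n$ is $O(e^{-n/C})+o(1)$. By induction these bounds hold up to $j=N-n$, and
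\[
e_{N-n}/w_{N-n}=e_n/w_n+V(\tau)+O(e^{-n/C})+o(1).
\]
The bound on $e_j$ for $n=L$ gives (c). For (b), apply the remaining $(n-L)q$ iterates, and let first $N$ and then $n$ tend to infinity. We have $f^{(n-L)q}_{\theta_r}(x_r+\lambda^{-n}Y)\to\Psi(\lambda^{-L}Y)$. With (\ref{e.entry}) this shows that the return map converges to $\lambda^\tau(V(\tau)+c_2\mu^\tau H(X))$. The statement on $f^q_{N,V}$ is the functional equation of $\Psi$.

Finally, choose $\tau_1$ with $c_2(\lambda\mu)^{\tau_1}=c_0$, translate $\tau$ by $\tau_1$, and use $\lambda^{-\tau_1}V(\cdot-\tau_1)$ in place of $V$.
\end{proof}

\section{Good Maps: The Inductive Step}\label{Good}

We fix $\gamma=1/200$ and $T=1000$, then a sufficiently small $\eta>0$, and then $\eps>0$ much smaller than $\eta$. In this section the constants in $O(\cdot)$ are absolute. Let
\[
B_0(\zeta)=e^{-2\arsinh(\zeta/2)},\qquad\text{so that}\quad B_0+1/B_0=2+\zeta^2 .
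\]
Given $b$, put $\Lambda_0=4\arsinh\sqrt{b/2}$, $R=2e^{\Lambda_0/2}$, $\nu_+=1$ and $\nu_-=-e^{\Lambda_0/4}$. All singularities will be placed in the four discs
\[
\Sigma=\bigcup_{\sigma=\pm}\ \big\{\nu_\sigma x:\ |x-B_0(\pm i/5)|\le1/50\big\},
\]
which do not meet $\R$. Let $\mathcal D=\{|x|<R\}\setminus\Sigma$. For $\Lambda\ge\Lambda_0$ we write
\[
\eps_\Lambda=\eps-\frac1\Lambda,\qquad \alpha_\Lambda=\frac1{100}+\frac1\Lambda,\qquad
Z_\Lambda=\Big\{|\re\zeta|\le T+\frac1\Lambda,\ |\im\zeta|\le\frac15+\frac1\Lambda\Big\}.
\]
The terms $1/\Lambda$ leave room for errors when $\Lambda$ increases. We call a quantity \emph{negligible} if for every $n$ it is bounded by $C_n\Lambda^{-n}$, with $C_n$ depending only on $n,\eta,\eps$. We write $u\simeq v$ if $u/v-1$ is negligible. Derivatives of negligible holomorphic functions are negligible at distance comparable to $1/\Lambda$ from the boundary. From now on $b$, and hence $\Lambda_0$, is sufficiently large. The Schwarzian derivative is denoted by $\Sch$.

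\begin{definition}\label{d.good}
Let $f$ have a canard arc with
\[
\Lambda:=\log\lambda\ge\Lambda_0,\qquad c\ge\Lambda^2h,\qquad P\cup\{x_*\}\subset\operatorname{int}\Sigma,\qquad\mathcal C\subset(-R,R).
\]
We call $f$ \emph{good} if for $\sigma=\pm$ there are intervals $J_\sigma=[t_\sigma-l_\sigma,t_\sigma+l'_\sigma]$ with the following properties.
\begin{itemize}
\item[(G1)] The four \emph{margins} $l_\pm,l'_\pm$ are at least $2\gamma\Lambda$. The translates of $J_+$ and $J_-$ by $\Lambda\Z$ are pairwise disjoint.
\item[(G2)] Every point $X=\sigma e^t$ with $\re t\in J_\sigma$ and $|\im t|\le\alpha_\Lambda$ lies in $\mathcal A$, and its orbit lies in $\mathcal D$. On this \emph{sector} $H(X)=-\sigma e^{-\psi(t)}$, with $\psi$ real and holomorphic, and
\[
|X^2\Sch H|\le\eps_\Lambda,\qquad\Big|\frac{XH''}{H'}+2\Big|\le2\eps_\Lambda,\qquad\Big|\frac{XH'}{H}+1\Big|\le4\eps_\Lambda .
\]
The same then holds over all translates of $J_\sigma$, and we extend $\psi$ accordingly.
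\item[(G3)] If $t,t'$ are consecutive points of $\{t_+,t_-\}+\Lambda\Z$, then $|\psi(t)-\psi(t')-(t-t')|\le\eta\Lambda$.
\item[(G4)] Let $X_\sigma=\sigma e^{t_\sigma}$ and $F_\sigma(X)=-H(X_\sigma X)/(X_\sigma H'(X_\sigma))$. There is a real holomorphic function $B_\sigma$ near $Z_\Lambda$ with $B_\sigma(0)=1$ such that the \emph{zone} $X_\sigma B_\sigma(Z_\Lambda)$ lies in $\mathcal A$ and
\begin{equation}\label{e.zone}
B_\sigma(\zeta)+F_\sigma(B_\sigma(\zeta))=1+F_\sigma(1)+\zeta^2 .
\end{equation}
The orbit of $X_\sigma B_\sigma(\zeta)$ lies in $\mathcal D$, except possibly at one time, independent of $\zeta$, when it equals $\nu_\sigma Y_\sigma(\zeta)$. Both $B_\sigma$ and $Y_\sigma$ are $\eps_\Lambda$-close to $B_0$ in $C^2(Z_\Lambda)$.
\end{itemize}
\end{definition}

These conditions are not affected if $X$ or $H$ is multiplied by a positive constant. Note that $|\psi'-1|\le4\eps$, and that $\log\mu=\Lambda+O(\eta\Lambda)$ by (G3). Since $(\log B_0)'$ has negative real part on $Z_\Lambda$, all functions $C^1$-close to $B_0$ on such a rectangle are injective. The sectors contain the two routes around the circle. The zones contain complex orbits which reach $\Sigma$, and will provide (A3) at the next step.

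\begin{lem}\label{l.start}
The map with $\omega=0/1$ and $\xi=0$ is good, with $\Lambda=\Lambda_0$ and all margins equal to $3\gamma\Lambda_0$.
\end{lem}

\begin{proof}
Let $A=\pi\sqrt{2b}$ and $\zeta(\theta)=A\sin(\pi\theta)/\pi$. Then $f_\theta(x)=2+\zeta(\theta)^2-1/x$. Take $\Gamma=B_0\circ\zeta$, $I=[-0.6,0.6]$ and $h=0.21/A$, so that $\varphi=4\arsinh(\zeta/2)$. Conditions (A1)--(A3) hold with $\theta_r=-\theta_a=1/2$ and $\zeta(\theta_*)=0.205\,i$. We have $\Lambda=\Lambda_0=O(\log A)$ and $c\ge1\ge\Lambda^2h$. Further $x_r=1/x_a=e^{-\Lambda/2}$ and $\mathcal C=[x_r,x_a]$.

After rescaling, $\Psi(X)=(X+x_r)/(1+x_rX)$ and $H(X)=-1/X$. Take $t_+=0$, $t_-=\Lambda/4$ and $B_\sigma=B_0$. For $X$ in a sector or a zone we have $z_0(X)\simeq X$, while $z_k(X)\simeq x_r$ for $k<0$ and $z_k(X)\simeq x_a$ for $k>0$. This gives (G1)--(G4).
\end{proof}

\begin{prop}\label{p.step}
Let $f$ be good, with all margins at least $\frac52\gamma\Lambda$. Choose a sign $\sigma$ and one of the two margins of $J_\sigma$. For infinitely many $N$ there is a polynomial $V$, in a bounded set, such that $\hat f=f_{N,V}$ is good and:
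\begin{itemize}
\item[(i)] $(1+\gamma)\Lambda\le\hat\Lambda\le(1+3\gamma)\Lambda$;
\item[(ii)] no margin decreases by more than $1$, and the chosen one increases by at least $\gamma\Lambda$;
\item[(iii)] in the chart $\Pi$, the real points of the new canard arc satisfy $X\in\sigma e^{J_\sigma}$.
\end{itemize}
\end{prop}

\begin{proof}
Hats refer to the new map. We take $c_0=1/H'(X_\sigma)$ in Proposition~\ref{p.renorm} and use $X/X_\sigma$ as the fibre coordinate. For $\sigma=-$ this is a reflection which exchanges the two signs. So we may write the proof for $\sigma=+$ and $t_+=0$. We drop the index $+$ from $F,B,Y,l,l'$, take $J_-\subset(0,\Lambda)$, and normalise $\psi$ by $F(e^t)=e^{-\psi(t)}$. Then $\psi(0)=O(\eps)$,
\begin{equation}\label{e.psi}
\psi(t)=t+O(\eta\Lambda)\quad\text{over }J_+\cup J_-\cup(J_++\Lambda),
\end{equation}
and (\ref{e.limit}) becomes $G_\tau(X)=\lambda^\tau V(\tau)-(\lambda\mu)^\tau F(X)$. For the $X$-component of $\mathcal K$ we take the sectors over these three intervals, together with the zones around $1$, $X_-$ and $\lambda$. In Proposition~\ref{p.renorm}(c) we take a neighbourhood of $\mathcal C$ inside $\mathcal D$.

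Fix a positive trigonometric polynomial $Q$, depending only on $\eta$, with $Q(0)=1$ and $|\log Q(\tau)-\operatorname{dist}(\tau,\Z)|\le\eta$ on $\R$. Put $A=e^{\gamma\Lambda/2}$ and
\begin{equation}\label{e.V}
V(\tau)=1+F(1)+v+\Big(\frac{A\sin\pi\tau}\pi\Big)^2Q(\tau)^{\lfloor\Lambda\rfloor},\qquad|v|\le\Lambda^{-10}.
\end{equation}
The degree of $V$ is at most $\Lambda^2/30$, so Proposition~\ref{p.renorm} applies. Let $Z^j=Z_{(1+j\gamma/4)\Lambda}$ for $0\le j\le4$, and let $d_j$ be the half-height of $Z^j$. The new arc will be a curve $X(\tau)$ of fixed points over the rectangle
\[
|\re\tau|\le\tfrac12+\tfrac\gamma{10},\qquad|\im\tau|\le d_2/A .
\]
Steps 1--3 apply to $G_\tau$ and, for large $N$, equally to the true return map.

\medskip\noindent\emph{Step 1: The arc near its turning point.}
Substitute $\tau=\zeta/A$ and $X=B(\tilde\zeta)$, with $\zeta\in Z^1$ and $\tilde\zeta\in Z^0$. By (\ref{e.zone}) the fixed point equation reads
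\[
\tilde\zeta^2=\zeta^2+v+\text{negligible},
\]
where the error is real, holomorphic, and continuous in $v$. By Rouch\'e's theorem it has two roots $\tilde\zeta$. By the residue formula their sum is negligible, and the square of their difference is $4(\zeta^2+v)$ up to a negligible error. Choose $v$ such that the minimum of this square over real $\zeta$ is $0$. Then $v$ is negligible, and the square has one double zero and no others. So it has a holomorphic square root, and we obtain a real holomorphic solution $\tilde\zeta=\zeta+{}$negligible.

Differentiating (\ref{e.zone}) gives $-F'(B(\zeta))=1-2\zeta/B'(\zeta)$. Hence the logarithm of the multiplier along this solution is
\begin{equation}\label{e.inner}
\hat\varphi=4\arsinh(\zeta/2)+O(\eps)\quad\text{in }C^1(Z^2).
\end{equation}
In particular $\re(d\hat\varphi/d\zeta)>0$, and (A1) holds on this part of the rectangle.

\medskip\noindent\emph{Step 2: The rest of the arc.}
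Let $|\re\tau|\ge(T-2)/A$. Put $U=\lambda^\tau V(\tau)$ if $\re\tau<0$, and $U=\mu^{-\tau}V(\tau)$ if $\re\tau>0$. From (\ref{e.V}) we get $|\arg U|\le1/T$. If $|\re\tau|\le\Lambda^{-2}$, then $T^2/2\le|U|\le A^2$. Otherwise
\begin{equation}\label{e.U}
\log|U|=\big(\gamma-2\max(|\re\tau|-\tfrac12,0)+O(\eta)\big)\Lambda .
\end{equation}
In the two cases $\re\tau<0$ and $\re\tau>0$, the fixed point equation is
\[
X=U-(\lambda\mu)^\tau F(X),\qquad\text{respectively}\qquad F(X)=U-(\lambda\mu)^{-\tau}X .
\]
Take $X$, respectively $F(X)$, as the unknown, in the unit disc around $U$. Since $|\psi'-1|\le4\eps$, the corresponding points $X$ lie in the sector over $J_+$, and the last term in the equation has modulus at most $|U|^{-1/2}$. So there is a unique solution in the disc, and it is simple. By uniqueness it continues the solution of Step~1.

With $t=\log X(\tau)$ we have, for the limit map,
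\[
\hat\varphi=\tau\log(\lambda\mu)-t-\psi(t)+\log\psi'(t).
\]
Here $|\re t|\ge10$, and $\re t$ and $\re\tau$ have opposite signs. Thus $\re\hat\varphi$ has the sign of $\re\tau$, and $|\im\hat\varphi|<1$. This completes (A1). It also gives (iii), and hence $\hat{\mathcal C}\subset(-R,R)$ by (G2) and Proposition~\ref{p.renorm}(c).

\medskip\noindent\emph{Step 3: Conditions (A2) and (A3).}
For real $\tau$ with $|\tau|\ge\Lambda^{-2}$, (\ref{e.U}) yields
\[
\hat\varphi(\tau)/\Lambda=2\tau+2\operatorname{sign}(\tau)\big(\gamma-2\max(|\tau|-\tfrac12,0)\big)+O(\eta),
\]
and $\hat\varphi=O(\Lambda)$ everywhere. The main term is odd. Therefore $\int_{\tau_r-1}^{\tau_r}\hat\varphi=0$ for some $\tau_r=\frac12+O(\eta)$. An interval of length $1$ in $\tau$ has length $1/q_N$ in $\theta$. Measured in $\tau$, we have $\hat c\ge\Lambda/5$ and $\hat h\le1/A$, and at the ends of the real segment $\hat\Phi$ exceeds $\hat c$ by at least $\gamma\Lambda/20$. Also
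\[
\hat\Lambda=\hat\varphi(\tau_r)=(1+2\gamma+O(\eta))\Lambda .
\]
This proves (A2), (i) and $\hat c\ge\hat\Lambda^2\hat h$.

By Proposition~\ref{p.renorm}(c), the new periodic orbits avoid the new singular set $\hat P\subset\operatorname{int}\Sigma$. They can meet $\Sigma$ only if $\zeta=A\tau\in Z^2$, and only at the exceptional time of (G4). At that time their position is $\nu_\sigma Y(\tilde\zeta)+o(1)$. This is an injective function of $\zeta$, with non-zero derivative. Let $\zeta_*$ be the point at height $d_3$ with $\re\hat\varphi=0$. By (\ref{e.inner}), $\zeta_*=i/5+O(\eps)$. The corresponding position $\hat x_*$ lies in $\operatorname{int}\Sigma$, and (A3) holds.

\medskip
It remains to study the new transition map. Along a subsequence of $N$, the numbers $v$ and $\tau_r$ and the arcs converge. Hyperbolic fixed points and their linearising maps depend continuously on the map. It is therefore enough to prove the required estimates, with room to spare, for the limit
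\[
G(X)=\text{const}-\tilde F(X),\qquad\tilde F=(\lambda\mu)^{\tau_r}F .
\]

\noindent\emph{Step 4: The new transition map contains a copy of the old one.}
The repelling fixed point is $X_r=X(\tau_r)$. By the statement on $f^q_{N,V}$ in Proposition~\ref{p.renorm}(b), the attracting one is $X_a=\lambda X(\tau_r-1)$. By (\ref{e.U}),
\begin{equation}\label{e.fixed}
\log X_r=(-\gamma+O(\eta))\Lambda,\qquad\log X_a=(1+\gamma+O(\eta))\Lambda .
\end{equation}
From $X_a-X_r=\tilde F(X_r)-\tilde F(X_a)$ we get $\tilde F(X_r)\simeq X_a$, and so $\hat\lambda=(1+O(\eps))X_a/X_r$.

By (G2), $G$ is univalent on discs of fixed relative radius around $X_r$ and $X_a$. The local inverse at $X_r$ is therefore defined and strongly contracting on a disc of radius comparable to $X_a$, and so is $G$ itself at $X_a$. The linearising maps are univalent on these discs, and Koebe's distortion theorem gives
\begin{equation}\label{e.koebe}
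\hat\Psi(w)=X_r+w\big(1+O(|w|/X_a)\big),\qquad\Upsilon(X_a+w)=w\big(1+O(|w|/X_a)\big)
\end{equation}
when $|w|/X_a$ is below an absolute constant. Here $\Upsilon$ is the linearising coordinate at $X_a$. The Schwarzian derivatives of both maps are $O(X_a^{-2})$. The strict backward orbit of $\hat\Psi(w)$ stays in the sector near $X_r$, and the forward orbit of $X_a+w$ stays in the sector near $X_a$. We have $\hat H=\hat\mu^n\,\Upsilon\circ G^n\circ\hat\Psi$ whenever the right side is defined.

Suppose that $w$ lies in one of the three sectors or zones, shrunk by an amount comparable to $1/\Lambda$ in the variable $t$ or $\zeta$, and that $-\gamma\Lambda/4\le\log|w|\le\Lambda+\gamma\Lambda/4$. By (\ref{e.psi}) and (\ref{e.fixed}) the four ratios
\[
X_r/w,\qquad w/X_a,\qquad F(w)/F(X_r),\qquad F(X_a)/F(w)
\]
are negligible. Hence $\hat\Psi(w)\simeq w$ and $G(\hat\Psi(w))-X_a\simeq-\tilde F(w)$, so that
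\begin{equation}\label{e.copy}
\hat H(w)\simeq-\hat\mu\tilde F(w).
\end{equation}
Let $\hat J_-$ be $J_-$ with both margins reduced by $1$, and $\hat t_-=t_-$. Then (G2) for $\hat J_-$ follows from (\ref{e.copy}) and Proposition~\ref{p.renorm}(c).

\medskip\noindent\emph{Step 5: The other sector becomes longer.}
Put
\[
\hat J_+=[\Lambda-l+1,\ \hat\Lambda+l'-1].
\]
We check (G2) for $w=e^t$ with $\re t\in\hat J_+-\hat\Lambda$ and $|\im t|\le\alpha_{(1+\gamma)\Lambda}$. As $l'<\Lambda$, the ratio $w/X_a$ is negligible. Write $X_0=\hat\Psi(w)=X_r(1+y)$, so that $y\simeq w/X_r$. Then $X_0$ lies in the sector over $J_+$. With $g(y)=F(X_r(1+y))/F(X_r)$, its image is
\[
X_1=G(X_0)=X_r+\tilde F(X_r)\big(1-g(y)\big).
\]
By (G2) we have $g(y)=(1+y)^{-1+O(\eps)}$, and thus $1-g(y)=(1+O(\eps))\,y/(1+y)$. We claim that
\begin{equation}\label{e.weight}
k(y):=\frac{-yg'(y)}{1-g(y)}=\frac1{1+y}+O(\eps)\min\big(|y|,|y|^{-3/4}\big).
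\end{equation}
For $|y|\ge1$ this follows from $k=(1+O(\eps))g$. For $|y|\le1$ the bound on $XH''/H'$ gives
\[
\frac1{k(y)}=\int_0^1\frac{g'(sy)}{g'(y)}\,ds
=\int_0^1\Big(\frac{1+y}{1+sy}\Big)^2\big(1+O(\eps|y|)\big)\,ds=1+y+O(\eps|y|).
\]
Since $\arg y$ is small, (\ref{e.weight}) implies
\begin{equation}\label{e.squares}
\Big|\frac y{1+y}\Big|^2+|k(y)|^2\ \le\ 1-\frac{2\re y}{|1+y|^2}+O(\eps)\min\big(|y|,|y|^{-1}\big)\ \le\ 1 .
\end{equation}
This inequality is what prevents the distortion from growing in the course of the induction.

Now $k$ is the derivative of $\log(1-g)$ with respect to $\log y$. Integrating along a circular arc, we get $|\arg(1-g)|\le|\arg y|$. The lower bound on $|w|$ gives $|X_1-X_r|\ge2e^{\Lambda-l}\ge2$, so that $X_1\simeq X_1-X_r$. Also $|X_1|\le2X_a$. Thus $X_1$ lies in the sector over $J_++\Lambda$, and $\tilde F(X_1)/X_a$ is negligible. So (\ref{e.koebe}) applies to $G(X_1)$, and the whole $G$-orbit stays in the sectors. By Proposition~\ref{p.renorm}(c), the $\hat f$-orbit stays in $\mathcal D$.

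The logarithmic derivatives of $X_0$ and $X_1$ with respect to $\log w$ are $\simeq y/(1+y)$ and $\simeq k(y)$. We apply the chain rule for the Schwarzian to $\Upsilon\circ G\circ G\circ\hat\Psi$. The outer two maps make negligible contributions, so (\ref{e.squares}) gives
\[
|w^2\Sch\hat H(w)|\le\eps_\Lambda+\text{negligible}.
\]
Choose $\eps'$ halfway between $\eps_\Lambda$ and $\eps_{\hat\Lambda}$. As functions of $t$, the quantities $m_2=-w\hat H''/\hat H'-2$ and $m_1=-w\hat H'/\hat H-1$ satisfy
\[
m_2'=-m_2-\tfrac12m_2^2-w^2\Sch\hat H,\qquad m_1'=(1+m_1)(m_1-m_2).
\]
Modulo $\hat\Lambda$, both ends of $\hat J_+$ lie in the range of (\ref{e.copy}). So $|m_2|<2\eps'$ at the left end and $|m_1|<4\eps'$ at the right end. Along horizontal lines the disc $|m_2|\le2\eps'$ is forward invariant, and then the disc $|m_1|\le4\eps'$ is backward invariant. This proves (G2) for $\hat J_+$.

\medskip\noindent\emph{Step 6: The remaining conditions.}
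We take $\hat t_+=\Lambda$ if the chosen margin is $l'$, and $\hat t_+=\hat\Lambda$ if it is $l$. The chosen margin grows by $\hat\Lambda-\Lambda-1$, and the other three decrease by $1$. The interval $\hat J_-$ lies between $\hat J_+-\hat\Lambda$ and $\hat J_+$. This gives (ii) and (G1).

By (\ref{e.copy}), $\hat\psi-\psi$ takes the same value at $0$, $t_-$ and $\Lambda$, up to a negligible error. Over each of the intervals $[\Lambda-\hat\Lambda,0]$ and $[\Lambda,\hat\Lambda]$, the function $\hat\psi(t)-t$ changes by at most $4\eps(\hat\Lambda-\Lambda)$. Since $4\eps<\eta/2$, (G3) follows.

For (G4) we treat both signs at once, and represent $\hat t_\pm$ by $0$, $\Lambda$ or $t_-$. By (\ref{e.copy}), $\hat F_\pm\circ B_\pm-F_\pm\circ B_\pm$ is negligible on $Z^1$. As $\hat F'_\pm(1)=-1$, the function $B_\pm+\hat F_\pm\circ B_\pm-1-\hat F_\pm(1)$ vanishes to second order at $0$. So it equals $\hat\zeta^2$ for a real holomorphic coordinate $\hat\zeta\simeq\zeta$. Put $\hat B_\pm(\hat\zeta)=B_\pm(\zeta)$. The $G$-orbit of a point in the new zone passes once through the old zone, at a parameter negligibly close to $\hat\zeta$, and otherwise stays in the sectors. By Proposition~\ref{p.renorm}(c) there is again one exceptional time, and $\hat B_\pm-B_\pm$ and $\hat Y_\pm-Y_\pm$ are negligible in $C^2(Z^4)$. Note that $Z_{\hat\Lambda}\subset Z^4$.

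Finally, these orbits avoid $\hat P$, because they follow a compact family of orbits which avoid $P\cup\{x_*,\bar x_*\}$. They also avoid $\hat x_*$ and its conjugate. For the sign $\sigma$ this holds because $Y_\sigma$ is injective and $\zeta_*$ has height $d_3>d_4$. For the other sign the exceptional points lie in the opposite half-plane. So the new zones lie in $\hat{\mathcal A}$, and $\hat f$ is good.
\end{proof}

\section{Strangely Dispersed Minimal Sets: Proof of Theorem~\ref{t.main}}\label{Limit}

We first record how the choice of sign affects the rotation number. Lifts are chosen to depend continuously on $\omega$ and $\xi$. For a good map $f$ there is an integer $m$ such that $\tilde f^q$ moves the lifted arc by $m$ in the fibre direction. Put $\mathbf v=(q,p,m)$. The orbit of the arc meets every fibre, so $|\tilde f^{nq}_\theta(x)-x-nm|<1$ for all $n,\theta,x$. For fixed $n$, nearby maps satisfy the same bound with $2$ in place of $1$. Hence $(1,\omega,\rho)$ is as close as we like to $\mathbf v/q$ for all QPF maps sufficiently close to $f$.

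The real orbits in the two sectors leave $x_r$ on opposite sides and converge monotonically to $x_a$. If we lift them so that they start from the same lift of $x_r$, their limits differ by $1$. By Propositions~\ref{p.step}(iii) and~\ref{p.renorm}(c), a new periodic orbit follows the route of sign $\sigma$ once, and otherwise stays close to the old arc, as the proof of (c) shows. With (\ref{e.freq}) we get
\begin{equation}\label{e.vector}
\hat{\mathbf v}=N\mathbf v+\mathbf w_\sigma,\qquad\mathbf w_\sigma=\Big(q_0,\frac{pq_0+1}q,m_\sigma\Big),\qquad m_+=m_-+1,
\end{equation}
where $m_\pm$ do not depend on $N$. The vectors $\mathbf v,\mathbf w_+,\mathbf w_-$ are linearly independent. So for each $\mathbf k\in\Z^3\setminus\{0\}$ there is a sign $\sigma$ such that $\mathbf k\cdot\hat{\mathbf v}\ne0$ for all large $N$.

\begin{proof}[\bf Proof of Theorem~\ref{t.main}]
Let $\mathcal N=\hat\C\setminus\Sigma$, and enumerate $\Z^3\setminus\{0\}$. Starting from Lemma~\ref{l.start}, we construct good maps $f_n$ by Proposition~\ref{p.step}, in blocks of five steps. In the first step of a block we use (\ref{e.vector}) to achieve $\mathbf k\cdot\hat{\mathbf v}\ne0$ for the next vector $\mathbf k$ on the list. In the other four steps we enlarge each of the four margins once.

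Suppose that all margins are at least $3\gamma\Lambda$ at the start of a block. During the block $\Lambda$ grows by a factor of at most $(1+3\gamma)^5<1.08$, and the margins stay above $3\gamma\Lambda-5$. So the hypothesis of Proposition~\ref{p.step} holds at each step. At the end all margins are at least $4\gamma\Lambda-5>3\gamma\cdot1.08\Lambda$, and the construction continues.

At each step $N$ can be taken arbitrarily large. By Proposition~\ref{p.renorm}(a), we can therefore make $\omega_n$ and $\xi_n|_{\mathcal N}$ converge uniformly as fast as we like, keeping all $\xi_n$ arbitrarily small. In particular all $f_n$ and their limit $f$ are diffeomorphisms, and each inequality $\mathbf k\cdot(1,\omega,\rho)\ne0$ survives in the limit. Together with Theorem~\ref{t.known} this proves (i) and the uniqueness of the minimal set $M$.

Each $f_n$ has a periodic orbit in $\kreis\times[-R,R]$. An accumulation point of these orbits has its whole $f$-orbit in the same set. This proves (ii).

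For (iii), let $O\subset M$ be non-empty and relatively open, and choose another such set whose closure lies in $O$. Finitely many iterates of this closure cover $M$, so finitely many rotated copies of its projection cover $\kreis$. Hence the projection of $O$ has non-empty interior (compare \cite[Section~5]{GJS}).

The statement on components is contained in \cite{JK}, but here it has a short proof. Suppose some component of $M$ does not lie in a fibre. Then $M$ contains a continuum whose projection is an interval of length $d\in(0,\frac12)$. By minimality, and by taking Hausdorff limits of its iterates, every $(\theta,x)\in M$ lies in a continuum in $M$ which projects onto $[\theta,\theta+d]$. Joining such continua, we obtain a connected subset of the lift $\tilde M\subset\R^2$ which is unbounded to the right.

Let $\ell$ be a horizontal line which covers $\{x=\infty\}$, and let $\tilde O$ be the component of $\R^2\setminus\tilde M$ containing $\ell$. Every path from $\ell$ to $\ell\pm(0,1)$ meets an integer translate of the connected set just found. So $\tilde O$ is vertically bounded. By transitivity, some iterate $f^n$ with $n\ge1$ maps a point of the annulus $\{|x|>R\}$ into this annulus. Then $\tilde f^n(\tilde O)=\tilde O+(0,j)$ for an integer $j$, and so $\rho=j/n$. This contradicts (i).
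\end{proof}

\end{document}
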